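\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\sn}{\mathrm{sn}}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}

\title{A short proof of the PPW inequality in curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Edelen (\cite{edelen}) bounded the Dirichlet gap $\lambda_2 - \lambda_1$ of a domain, in a manifold of sectional curvature at most $k$, by a multiple of the gap of a ball in the spaceform of curvature $k$. We give a short proof, in which a Euclidean identity of Song-Zhang (\cite{song-zhang}) becomes a comparison inequality. The proof uses no symmetrization. It shows that the multiple can be taken to be $1$, and that the Ricci and isoperimetric hypotheses can be dropped.
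\end{abstract}

\maketitle

\section{Introduction}

In 1956 Payne, P\'olya and Weinberger \cite{ppw} conjectured that no plane domain has a larger ratio $\lambda_2/\lambda_1$ than the disk. Here $\lambda_i = \lambda_i(\Omega)$ are the eigenvalues of
\begin{equation}\label{eqn:pde}
\Delta u + \lambda u = 0, \quad u \in H^1_0(\Omega),
\end{equation}
on a bounded domain $\Omega$, whose boundary need not be regular. Ashbaugh-Benguria proved the conjecture in every dimension \cite{ab}, and later treated the hemisphere \cite{ab-sphere}. The hyperbolic case is due to Benguria-Linde \cite{bl}.

\begin{theorem}[PPW in spaceforms, \cite{ab, ab-sphere, bl}]\label{theorem:spaceforms}
Let $\Omega$ be a bounded domain in $\bR^n$, in $\bH^n$, or in a hemisphere of $S^n$. If $B$ is a geodesic ball in the same space with $\lambda_1(B) = \lambda_1(\Omega)$, then $\lambda_2(\Omega) \leq \lambda_2(B)$.
\end{theorem}

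Edelen \cite{edelen} found a version for variable curvature, and our purpose is to give a simpler proof of his theorem. To state it, let $N$ be the simply-connected $n$-dimensional spaceform of curvature $k$, where $n \geq 2$. Let $\sn_k$ solve $\sn_k'' + k\,\sn_k = 0$ with $\sn_k(0) = 0$, $\sn_k'(0) = 1$. Put $L = \pi/(2\sqrt{k})$ if $k > 0$, and $L = \infty$ otherwise.

Throughout, $M^n$ is complete and simply-connected with $\Sect_M \leq k$, and $\Omega \subset M$ is a bounded domain. When $k \leq 0$, $\hull\Omega$ denotes the closed convex hull of $\Omega$. When $k > 0$ we assume, as in \cite{edelen}, that $\Omega$ lies in a closed set $\hull\Omega$ which contains the minimizing geodesic between any two of its points, and satisfies
\begin{equation}\label{eqn:hull}
\diam(\hull\Omega) < \min\{ L, \inj M \}.
\end{equation}
(Two further conditions are imposed in \cite{edelen}: that $\hull\Omega$ have the same diameter as $\Omega$, and less than half the volume of $N$. We need neither.) For $k \leq 0$, \eqref{eqn:hull} holds by the Cartan-Hadamard theorem. In all cases $\hull\Omega$ is compact.

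\begin{theorem}[Edelen, \cite{edelen}]\label{theorem:edelen}
Let $\alpha \in (0,1]$ be such that every bounded domain in $M$ has at least $\alpha$ times the boundary area of the ball in $N$ of equal volume. Let $B_{\alpha,\Omega} \subset N$ be a geodesic ball with $\lambda_1(B_{\alpha,\Omega}) = \alpha^{-2}\lambda_1(\Omega)$, and suppose $\Ric_M \geq (n-1)K$ on $\hull\Omega$. Then
\[
\lambda_2(\Omega) - \lambda_1(\Omega) \leq \left( \frac{\sn_K(\diam\Omega)}{\sn_k(\diam\Omega)} \right)^{2n-2} \big(\lambda_2(B_{\alpha,\Omega}) - \lambda_1(B_{\alpha,\Omega})\big).
\]
Equality holds for geodesic balls in $M = N$, with $K = k$ and $\alpha = 1$.
\end{theorem}

Our argument makes no use of $\alpha$ or $K$, so it proves a stronger statement.

\begin{theorem}\label{theorem:main}
Let $M$ and $\Omega$ be as above, and let $B \subset N$ be any geodesic ball with $\lambda_1(B) \geq \lambda_1(\Omega)$. Then
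\[
\lambda_2(\Omega) - \lambda_1(\Omega) \leq \lambda_2(B) - \lambda_1(B).
\]
\end{theorem}

In particular no lower Ricci bound is needed, a point left open in \cite{edelen}. When $k = 0$ we can scale $B$ so that $\lambda_1(B) = \lambda_1(\Omega)$, and we obtain the Euclidean bound on the ratio.

\begin{corollary}
If $M^n$ is complete and simply-connected with $\Sect_M \leq 0$, then every bounded domain $\Omega \subset M$ satisfies
\[
\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)} \leq \frac{\lambda_2(B_1^n)}{\lambda_1(B_1^n)},
\]
where $B_1^n$ is the Euclidean unit ball.
\end{corollary}

\begin{remark}
A proof of the generalized Cartan-Hadamard conjecture, which gives $\alpha = 1$ for $k \leq 0$, has been announced in \cite{openai}. Inserting it into Theorem \ref{theorem:edelen} does not remove the factor involving $K$. We do not use it.
\end{remark}

\begin{remark}
Theorem \ref{theorem:main} contains the Euclidean and hyperbolic cases of Theorem \ref{theorem:spaceforms}. Like Theorem \ref{theorem:edelen}, it covers only those spherical domains allowed by \eqref{eqn:hull}.
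\end{remark}

The proof in \cite{edelen} symmetrizes functions from $M$ to $N$, establishes versions of the Faber-Krahn inequality and of Chiti's comparison theorem \cite{chiti}, and reparametrizes the test functions by volume. The resulting distortion is controlled by Bishop-Gromov. That proof also quotes a delicate monotonicity theorem for the energy density of the test functions, proved separately for each sign of $k$ in \cite{ab, ab-sphere, bl}. We need none of these steps. We take the test functions of \cite{ab} unchanged in normal coordinates, and estimate their energy by integrating by parts and completing a square. Beyond elementary spectral theory, we quote only the textbook comparison inequalities \eqref{eqn:comparison}.

In $\bR^n$ this square is known. It appears in an identity of Song-Zhang \cite[Proposition 3.2]{song-zhang}, which extends an estimate of Li-Tang-Zhang \cite{ltz} and was used to bound $\lambda_5/\lambda_4$. Huang-Song-Zhou-Zou restate the planar case in \cite[Proposition 2.1]{hszz-planar}, and give a formulation with general Euclidean vector fields in \cite[Lemma 2.3]{hszz-sum}. For $M = N = \bR^n$, our Theorem \ref{theorem:energy} follows from that identity. What we add is that on $M$ the curvature enters the identity only through a term $f \Delta r$, where $r$ is a distance function and $f \geq 0$, so an upper curvature bound gives the right sign. The facts needed about the model ball then follow from one Wronskian argument, valid for every $k$.

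Two other ideas are borrowed. Transplanting the ground state of a model ball under an upper curvature bound goes back to Cheng \cite{cheng}. The choice of base point is Weinberger's \cite{weinberger}; we find it by minimization, in the manner of Karcher \cite{karcher} and Laugesen \cite{laugesen}, which avoids a fixed point theorem.

\section{Preliminaries}

Write $\lambda_i = \lambda_i(\Omega)$, and let $u$ be a first eigenfunction of $\Omega$. Fix $B$ as in Theorem \ref{theorem:main}, with radius $R$ and eigenvalues $\mu_i = \lambda_i(B)$, and put $\gamma = \mu_2 - \mu_1$. Define
\[
m = (n-1)\frac{\sn_k'}{\sn_k}, \qquad V = \frac{n-1}{\sn_k^2}.
\]
Then $m' = -V$, and $V$ is strictly decreasing on $(0, L)$.

Given $p \in \hull\Omega$, identify $T_pM$ isometrically with $\bR^n$, and write $\exp_p^{-1}(x) = r\theta$ with $r = \dist(p,x)$ and $|\theta| = 1$. By \eqref{eqn:hull} these polar coordinates are defined, with $r < L$, on a ball about $p$ containing $\hull\Omega$. There the Gauss lemma and the metric and Laplacian comparison theorems for $\Sect_M \leq k$ (see \cite[Chapter 11]{lee}) give, away from $p$,
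\begin{equation}\label{eqn:comparison}
\nabla r \cdot \nabla \theta_i = 0, \qquad \sum_{i=1}^n |\nabla\theta_i|^2 \leq V(r), \qquad \Delta r \geq m(r).
\end{equation}
The middle inequality holds because $g_M \geq dr^2 + \sn_k(r)^2 g_{S^{n-1}}$, so that $d\theta$ has norm at most $1/\sn_k(r)$ on each of $n-1$ orthonormal vectors tangent to the geodesic sphere. In integrals over $\Omega$, functions of one variable are evaluated at $r$, and $u_r = \nabla u \cdot \nabla r$.

\begin{prop}\label{prop:parts}
If $p \in \hull\Omega$, and $f \geq 0$ is Lipschitz on $[0, \diam(\hull\Omega)]$ with $f(0) = 0$, then
\[
\int_\Omega (f' + mf) u^2 \leq -2 \int_\Omega f u u_r .
\]
\end{prop}

\begin{proof}
Since $f(0) = 0$, the function $f' + mf$ is bounded and the vector field $f(r)\nabla r$ is Lipschitz. Its divergence is $f' + f\Delta r \geq f' + mf$ almost everywhere. The divergence theorem gives the inequality with any function in $C_c^\infty(\Omega)$ in place of $u$, and these are dense in $H^1_0(\Omega)$.
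\end{proof}

\begin{corollary}\label{cor:radius}
We have $R \leq L$.
\end{corollary}

\begin{proof}
We may assume $k > 0$. The function $f = \sqrt{k}\tan(\sqrt{k}\, r)$ satisfies $f' + mf = nk + f^2$, and $-2fuu_r \leq f^2u^2 + |\nabla u|^2$. Proposition \ref{prop:parts} therefore gives $nk \leq \lambda_1 \leq \mu_1$. But $nk$ is the first eigenvalue of the hemisphere, with eigenfunction $\cos(\sqrt{k}\, r)$, and larger balls have smaller first eigenvalue.
\end{proof}

The first eigenfunction of $B$ is a radial function $z(r)$, positive on $[0,R)$, with
\begin{equation}\label{eqn:z}
z'' + mz' + \mu_1 z = 0, \qquad z'(0) = z(R) = 0.
\end{equation}
Since $(\sn_k^{n-1} z')' = -\mu_1 \sn_k^{n-1} z$, we have $z' < 0$ on $(0,R]$. The form of the second eigenfunction is also standard (see \cite{ab, ab-sphere, bl}), and we recall the reason.

\begin{prop}
There is a smooth function $J$ on $[0,R]$, positive on $(0,R)$, with
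\begin{equation}\label{eqn:J}
J'' + mJ' + (\mu_2 - V) J = 0, \qquad J(0) = J(R) = 0.
\end{equation}
\end{prop}

\begin{proof}
Separate variables on $B$. Spherical harmonics of degree $\ell$ contribute the potential $\ell(\ell+n-2)/\sn_k^2$, which increases with $\ell$ and equals $V$ when $\ell = 1$. So $\mu_2 = \min\{\nu_0, \nu_1\}$, where $\nu_0$ is the second eigenvalue for $\ell = 0$, and $\nu_1$ is the first for $\ell = 1$.

The radial eigenfunction $y$ belonging to $\nu_0$ changes sign and vanishes at $R$, so $y'(\rho) = 0$ for some $\rho \in (0,R)$. Also $y'(0) = 0$. Differentiating the equation for $y$ and using $m' = -V$, we see that $y'$ is a Dirichlet eigenfunction of the $\ell = 1$ problem on $(0,\rho)$, with eigenvalue $\nu_0$. By domain monotonicity $\nu_1 \leq \nu_0$. Hence $\mu_2 = \nu_1$, and we take for $J$ the positive ground state of the $\ell = 1$ problem. It is smooth, being the restriction of the eigenfunction $J(r)\theta_1$ to a radius.
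\end{proof}

\section{Sturm and Picone}

On $[0,R)$ define
\[
h = \frac{J}{z}, \qquad b = -\frac{z'}{z}.
\]
Both vanish at $0$ and are positive on $(0,R)$. The zeros of $z$ and $J$ at $R$ are simple, so $h$ and $(R-r)b$ extend smoothly to $[0,R]$, with positive values at $R$. Scale $J$ so that $h(R) = 1$, and set $h = 1$, $b = 0$ on $[R,\infty)$. On $(0,R)$, equations \eqref{eqn:z} and \eqref{eqn:J} become
\begin{equation}\label{eqn:odes}
b' + mb = \mu_1 + b^2, \qquad h'' + (m - 2b)h' = (V - \gamma) h .
\end{equation}
As $r \uparrow R$ we have $b \to \infty$, while the second equation keeps $bh'$ bounded. Thus $h'(R) = 0$.

The only further information we need about $B$ comes from a standard argument of Sturm type.

\begin{lemma}\label{lemma:sturm}
We have $h' \geq 0$ on $[0,R]$, and $V(r) < \gamma$ for $R \leq r < L$.
\end{lemma}

\begin{proof}
The Wronskian $W = \sn_k^{n-1} z^2 h'$ vanishes at $0$ and $R$, and by \eqref{eqn:odes}
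\[
W' = \sn_k^{n-1} z^2 h \, (V - \gamma).
\]
By Rolle's theorem $V(r_0) = \gamma$ for some $r_0 \in (0,R)$. Now $V$ is strictly decreasing on $(0,L)$, and $R \leq L$ by Corollary \ref{cor:radius}. So $V < \gamma$ on $(r_0, L)$, and $W$ increases on $[0,r_0]$ and decreases on $[r_0,R]$. Hence $W \geq 0$.
\end{proof}

We now prove the main estimate, a curved form of \cite[Proposition 3.2]{song-zhang}. The square which appears is the one in Picone's identity, since $\nabla u + bu\nabla r = z\nabla(u/z)$ where $r < R$.

\begin{theorem}\label{theorem:energy}
For every $p \in \hull\Omega$,
\[
\int_\Omega \big( (h')^2 + V h^2 \big) u^2 \leq \gamma \int_\Omega h^2 u^2 .
\]
\end{theorem}

\begin{proof}
Put
\[
Q = (h')^2 + (V-\gamma)h^2, \qquad \eta = 1 - h^2, \qquad f = hh' + \eta b .
\]
By Lemma \ref{lemma:sturm}, $\eta \geq 0$ and $f \geq 0$. Since $h'(R) = 0$, $\eta$ vanishes to at least second order at $R$, where $b$ has a simple pole. So $\eta b^2$ is bounded, and $f$ is smooth on $[0,R]$ with $f(0) = f(R) = 0$. As $f = 0$ beyond $R$, it is Lipschitz. Also $Q$ is bounded on $\Omega$, because $h(0) = 0$.

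On $(0,R)$, equations \eqref{eqn:odes} give
\begin{align*}
(hh')' + m\, hh' &= Q + 2bhh', \\
(\eta b)' + m\, \eta b &= \eta(\mu_1 + b^2) - 2bhh' .
\end{align*}
Adding, we find that
\begin{equation}\label{eqn:pointwise}
Q + \eta(\mu_1 + b^2) \leq f' + mf
\end{equation}
holds with equality on $(0,R)$. It also holds on $(R,L)$, where $f = \eta = 0$ and $Q = V - \gamma < 0$. Therefore Proposition \ref{prop:parts} yields
\begin{equation}\label{eqn:integrated}
\int_\Omega Q u^2 + \int_\Omega \eta(\mu_1 + b^2)u^2 \leq -2\int_\Omega hh' u u_r - 2\int_\Omega \eta b\, u u_r .
\end{equation}

Testing \eqref{eqn:pde} against $\eta(r) u \in H^1_0(\Omega)$, and using $\eta' = -2hh'$, we get
\[
-2\int_\Omega hh' u u_r = \int_\Omega \eta \big( \lambda_1 u^2 - |\nabla u|^2 \big).
\]
Substitute this into \eqref{eqn:integrated} and collect terms:
\[
\int_\Omega Q u^2 \leq -\int_\Omega \eta\, |\nabla u + b u \nabla r|^2 - (\mu_1 - \lambda_1)\int_\Omega \eta u^2 \leq 0 . \qedhere
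\]
\end{proof}

\section{Proof of Theorems}

Let $P$ be a Lipschitz function on $\Omega$ with $\int_\Omega P u^2 = 0$. Then $Pu \in H^1_0(\Omega)$ is orthogonal to $u$, and so
\begin{equation}\label{eqn:gap}
(\lambda_2 - \lambda_1) \int_\Omega P^2 u^2 \leq \int_\Omega \big( |\nabla(Pu)|^2 - \lambda_1 P^2u^2 \big) = \int_\Omega |\nabla P|^2 u^2 .
\end{equation}
The equality comes from testing \eqref{eqn:pde} against $P^2u$. We will take $P = h(r)\theta_i$, which requires a suitable base point.

\begin{lemma}\label{lemma:center}
There is a $p \in \hull\Omega$ for which the vector $X(p) = \int_\Omega h(r)\,\theta\, u^2 \in T_pM$ is zero.
\end{lemma}

\begin{proof}
Let $G(t) = \int_0^t h$, and
\[
\Phi(p) = \int_\Omega G(\dist(p,x))\, u(x)^2 \, dx .
\]
By \eqref{eqn:hull} and $G'(0) = 0$, the function $\Phi$ is $C^1$ near $\hull\Omega$. The first variation of distance gives $\nabla\Phi = -X$.

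Let $p$ minimize $\Phi$ on the compact set $\hull\Omega$. For any $x \in \Omega \setminus \{p\}$, the geodesic from $p$ to $x$ has initial direction $\theta(x)$ and stays in $\hull\Omega$. Hence $X(p) \cdot \theta(x) \leq 0$. Multiplying by $h(r)u^2 \geq 0$ and integrating in $x$ gives $|X(p)|^2 \leq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Take $p$ from Lemma \ref{lemma:center}, and let $P_i = h(r)\theta_i$ for $i = 1, \ldots, n$. These functions are Lipschitz, because $h$ is Lipschitz with $h(0) = 0$, and they satisfy $\int_\Omega P_i u^2 = 0$. By \eqref{eqn:comparison},
\[
\sum_i P_i^2 = h^2, \qquad \sum_i |\nabla P_i|^2 = (h')^2 + h^2 \sum_i |\nabla\theta_i|^2 \leq (h')^2 + Vh^2 .
\]
Summing \eqref{eqn:gap} over $i$ and applying Theorem \ref{theorem:energy}, we obtain
\[
(\lambda_2 - \lambda_1)\int_\Omega h^2u^2 \leq \int_\Omega \big( (h')^2 + Vh^2 \big) u^2 \leq \gamma \int_\Omega h^2u^2 .
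\]
Since $h > 0$ on $(0,\infty)$, it follows that $\lambda_2 - \lambda_1 \leq \gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:edelen}]
Since $\alpha \leq 1$, Theorem \ref{theorem:main} applies with $B = B_{\alpha,\Omega}$. On $\hull\Omega$ we have $(n-1)K \leq \Ric_M \leq (n-1)k$, so $K \leq k$. As $\diam\Omega < L$, this gives $\sn_K(\diam\Omega) \geq \sn_k(\diam\Omega) > 0$. Thus the factor in Theorem \ref{theorem:edelen} is at least $1$, and the inequality follows. If $\Omega$ is a geodesic ball in $M = N$, with $K = k$ and $\alpha = 1$, then the factor is $1$ and $B_{\alpha,\Omega}$ is congruent to $\Omega$, so equality holds.
\end{proof}

\end{document}
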